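\documentclass[hidelinks]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\def\R{\mathbb{R}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dTV}{d_{TV}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Optimal estimation of the null distribution in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Among $n$ independent Gaussian vectors in $\R^d$ with covariance $\sigma^2I_d$, all but $k<n/2$ share a common mean, and the other means are arbitrary. Kotekal and Gao found the minimax rate for estimating the common mean when $d=1$. Later work gave sample complexity bounds for $d>1$ but did not determine the rate. We show that, for all $d$ and all $k<n/2$, the minimax squared error is of order
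\[
\sigma^2\left[\frac dn+\frac kn\sqrt{\frac dn}+\frac{k^2}{n^2}\log^{-1}\left(e+\frac{k^2(n-2k)^2}{n^3}\right)+\log\left(1+\frac{n}{(n-2k)^2}\right)\right].
\]
Because of the second term, this is not the sum of the parametric and the univariate rates. The rate is attained in polynomial time without knowledge of $k$ or $\sigma$, and it also determines the rate for estimating the null distribution in total variation. For $d=1$ we further obtain the exact constant: the minimax error is asymptotic to $\sigma\arcsin(\frac{k}{n-k})/\sqrt{\log n}$ whenever $k$ and $n-2k$ are both $n^{1-o(1)}$.
\end{abstract}

\section{Introduction}

Suppose that we observe the vectors
\begin{equation}\label{model}
X_j=\theta+\gamma_j+\sigma Z_j\in\R^d,\qquad j=1,\dots,n,
\end{equation}
with $Z_1,\dots,Z_n$ independent $N(0,I_d)$. The target is the null location $\theta$. The scale $\sigma>0$ and the effects $\gamma_j\in\R^d$ are unknown. The only assumption is that the number $\|\gamma\|_0$ of nonzero effects is at most $k$, where $k<n/2$. We call $\cI=\{j:\gamma_j=0\}$ the inliers and $\cO=\cI^c$ the outliers, and write $P_{\theta,\gamma,\sigma}$ for the law of the data. Two literatures have studied this model.

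\subsection{Large-scale inference}

For $d=1$, (\ref{model}) is a form of Efron's two-groups model, and $N(\theta,\sigma^2)$ is his empirical null \cite{efron}. Jin and Cai \cite{jincai,caijin} estimated it through the characteristic function under regularity conditions on the effects, and Carpentier et al.\ \cite{cdrv} treated effects of one sign. Kotekal and Gao \cite{kg} solved the problem for unrestricted effects. With
\[
\eps=\frac kn,\qquad \kappa=\frac{n-2k}{n},\qquad n_*=n\eps^2\kappa^2,
\]
their minimax rate for $|\hat\theta-\theta|^2/\sigma^2$ can be written as
\begin{equation}\label{rate1}
\frac{\eps^2}{\log(e+n_*)}+\log\left(1+\frac1{n\kappa^2}\right).
\end{equation}
Their upper and lower bounds agree up to unspecified constants. Wang, Chai and Gao \cite{wcg} have since studied adaptive confidence intervals in the same univariate model.

\subsection{Robust statistics}

In robust statistics, (\ref{model}) is called mean-shift contamination. The benchmark is Huber's model, in which the minimax squared error is of order $\sigma^2(d/n+\eps^2)$ for small $\eps$ \cite{cgr}. Collier and Dalalyan \cite{cd} analyzed thresholding estimators under multivariate mean shifts.

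The closest earlier result is due to Diakonikolas, Iakovidis, Kane and Pittas \cite{dikp}. For known $\sigma=1$ and contamination at most $0.49$, their polynomial-time algorithm reaches Euclidean error $\rho$ with
\begin{equation}\label{dikpbound}
\tilde O\big(d/\rho^{2+o(1)}+2^{O(1/\rho^2)}\big)
\end{equation}
samples. They also extend it to any contamination level bounded away from $1/2$. The bound (\ref{dikpbound}) hides logarithmic factors and does not improve as $\eps$ decreases. Diakonikolas, Iakovidis, Kane and Liu \cite{dikl} treat general noise laws. Their Gaussian upper bound is $\tilde O(d\,e^{O(\eps^2/\rho^2)})$, obtained by searching a cover of exponential size. Kalavasis et al.\ \cite{kklz} give efficient algorithms when the characteristic function of the noise decays slowly. None of these results determines the minimax rate as a function of $(k,n,d)$.

\subsection{Main contribution}

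Define
\begin{equation}\label{rate}
r(k,n,d)^2=\frac dn+\eps\sqrt{\frac dn}+\frac{\eps^2}{\log(e+n_*)}+\log\left(1+\frac1{n\kappa^2}\right).
\end{equation}
Our main result is that $\sigma r(k,n,d)$ is the minimax rate for $\|\hat\theta-\theta\|$, for every $d\ge1$ and every $1\le k<n/2$ (Theorems \ref{thm:upper} and \ref{thm:lower}). A single polynomial-time estimator attains it without knowing $k$ or $\sigma$ (Theorem \ref{thm:adapt}). For $d=1$, (\ref{rate}) has the order of (\ref{rate1}). In general, consistent estimation is possible exactly when $d/n\to0$ and $(n-2k)/\sqrt n\to\infty$. For $k\le n/4$ there are three regimes:
\[
r(k,n,d)^2\asymp
\begin{cases}
\frac dn&\text{if } k\le\sqrt{nd},\\[2pt]
\frac kn\sqrt{\frac dn}&\text{if } \sqrt{nd}<k\le\sqrt{nd}\,\log(ed),\\[2pt]
\frac{k^2}{n^2}\log^{-1}\big(\frac{ek^2}{n}\big)&\text{if } k>\sqrt{nd}\,\log(ed).
\end{cases}
\]

\begin{remark}[Sample complexity]
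For fixed $\eps\in(0,1/2)$ and small $\rho$, the number of samples needed for error $\rho\sigma$ is
\[
\Theta(d/\rho^4)+e^{\Theta(1/\rho^2)}.
\]
The correct power of $1/\rho$ is thus four. This does not contradict (\ref{dikpbound}). The term in $d$ matters only when $\rho^{-2}\lesssim\log d$, and there the hidden logarithms absorb the difference.
\end{remark}

Our second result sharpens (\ref{rate1}) in its own setting. When $d=1$ and $k\wedge(n-2k)=n^{1-o(1)}$, which includes every fixed proportion of nonnulls below one half, the minimax error is
\[
(1+o(1))\,\frac{\sigma}{\sqrt{\log n}}\arcsin\left(\frac{k}{n-k}\right)
\]
(Theorem \ref{thm:sharp}). Finally, the minimax rate for estimating $N(\theta,\sigma^2I_d)$ in total variation is $1\wedge r(k,n,d)$ (Theorem \ref{thm:tv}).

The overall plan of the upper bound comes from \cite{dikp}: start from a rough estimate, reduce the dimension repeatedly using Gaussian weights and principal components, and finish with a net. Recursive reduction with such weights goes back to Lai, Rao and Vempala \cite{lrv}. Three changes make the plan optimal. First, the weights and the principal components are computed in orthogonal random subspaces. The weights are then independent of the noise they multiply, which removes the logarithms and the need to know $\sigma$. Second, the last step follows the phase of the empirical characteristic function, and works as soon as $n-2k$ exceeds a large multiple of $\sqrt n$. Third, the rough estimate is selected by a cross-fitted tournament that remains optimal down to $n-2k=1$.

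\subsection{Notation}

The norm $\|\cdot\|$ is Euclidean for vectors and spectral for matrices, and $P_V$ is the orthogonal projection onto $V$. Eigenvalues are listed in decreasing order. We write $\varphi$ for the standard normal density, $\delta_x$ for a point mass, and $\Arg$ for the principal argument. Constants $C,c>0$ may change from line to line, and depend only on what the statement being proved allows. Estimators may be randomized. Running times count real arithmetic, eigendecompositions and linear programs of polynomial size as polynomial-time operations. The standard inequalities that we use by name can be found in \cite{blm,tsybakov}.

\section{A phase-based estimator}\label{sec:phase}

We begin in low dimension. Call a pair $(\tilde\theta,\tilde\sigma)$ \emph{$K$-accurate} if
\[
\|\tilde\theta-\theta\|\le K\sigma\qquad\text{and}\qquad \sigma/2\le\tilde\sigma\le2\sigma .
\]
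Suppose that such a pair is given, along with $b$ observations in $\R^m$ of which a fraction at most $\eps<1/2$ are outliers. The function $\hat\psi(\omega)=b^{-1}\sum_je^{i\langle\omega,X_j-\tilde\theta\rangle}$ has expectation
\begin{equation}\label{popcf}
e^{i\langle\omega,\theta-\tilde\theta\rangle}\,e^{-\sigma^2\|\omega\|^2/2}\,\big(1-\eps+\eps z(\omega)\big),\qquad |z(\omega)|\le1 .
\end{equation}
The last factor stays in the right half-plane, so it never winds around the origin. The middle factor has no effect on the phase. Hence the phase accumulated along a ray from $0$ to $\omega$ is $\langle\omega,\theta-\tilde\theta\rangle+O(\eps)$, however long the ray is. The estimator of Jin and Cai \cite{jincai} is the derivative of this phase at one frequency, and ours is its average along the ray.

Fix $L\ge m$ and put $\tau=\sqrt L/\tilde\sigma$. Let $\mathcal U$ be a $\frac12$-net of the unit sphere with at most $e^{Cm}$ points. One such net is obtained by normalizing the nonzero points of $(2\sqrt m)^{-1}\mathbb Z^m$ of norm at most $2$. Define
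\begin{equation}\label{phase}
y_u=\frac1\tau\sum_{l=1}^{b}\Arg\frac{\hat\psi(l\tau u/b)}{\hat\psi((l-1)\tau u/b)},\qquad
\hat\theta=\tilde\theta+\argmin_{\mu\in\R^m}\max_{u\in\mathcal U}|\langle u,\mu\rangle-y_u|,
\end{equation}
with undefined terms set to zero. The minimization is a linear program.

\begin{proposition}\label{prop:phase}
Let $(\tilde\theta,\tilde\sigma)$ be nonrandom and $K$-accurate. Suppose that $L\ge m$ exceeds a constant depending only on $K$, and that $b(1-2\eps)^2\ge e^{10L}$. Then, for a universal $C$, with probability at least $1-Ce^{-L}$,
\[
\|\hat\theta-\theta\|\le C\sigma\left(\frac{\eps}{\sqrt L}+\frac{e^{3L}}{\sqrt b}\right).
\]
\end{proposition}

\begin{remark}[Uniformity in the frequency]
An empirical characteristic function is almost periodic, so it is not uniformly within $O(b^{-1/2})$ of its mean over all frequencies. A union bound over our grid would lose a factor $\sqrt{\log b}$, which is too much near the consistency boundary. The proof avoids this loss. The irregular part of the noise has small variance at exactly those frequencies where the last factor of (\ref{popcf}) is near zero.
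\end{remark}

\section{Methodology: high dimension}

\subsection{Pilot estimators}

The pilots must be accurate to constant order whenever that is possible. They will also serve as our final estimator when it is not.

\begin{proposition}\label{prop:pilot}
Fix $\delta\in(0,1)$. There are polynomial-time estimators $\tilde\theta,\tilde\sigma$ using neither $k$ nor $\sigma$, and a constant $C$ depending only on $\delta$, with the following property. If $n\ge C$ and $\|\gamma\|_0\le k<n/2$, then with probability at least $1-\delta$,
\[
\frac\sigma2\le\tilde\sigma\le2\sigma,\qquad
\|\tilde\theta-\theta\|^2\le C\sigma^2\left(\frac dn+\log\Big(e+\frac1{n\kappa^2}\Big)\right).
\]
\end{proposition}

The construction is in Appendix \ref{app:pilot}. A filter from list-decodable estimation \cite{dkklt} produces a bounded number of candidates. These are compared by counting points in wide windows, as in the kernel mode estimator of \cite{kg2,kg}. When $n-2k\ll\sqrt n$, a random half of the sample can have a majority of outliers, so ordinary sample splitting fails. Instead, each half supplies directions for the other, and the two counts are added.

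\subsection{A dimension reduction step}\label{sec:reduce}

Let $V\subset\R^d$ have dimension $D>L\ge20$, and take a batch of $b$ observations. Draw a uniformly random subspace $A\subset V$ of dimension $\lceil D/2\rceil$, and let $B$ be its orthogonal complement in $V$. Set
\[
H=\Big(\frac DL\Big)^{3/4},\qquad w_j=\exp\left(-\frac{\|P_A(X_j-\tilde\theta)\|^2}{2\tilde\sigma^2H}\right),\qquad p_j=\frac{w_j}{\sum_lw_l},
\]
and
\[
\bar X=\sum_jp_jX_j,\qquad \hat\Sigma=\sum_jp_j\,P_B(X_j-\bar X)(X_j-\bar X)^\top P_B .
\]
Regard $\hat\Sigma$ as an operator on $B$, and let $W\subset B$ be spanned by eigenvectors of its $\lfloor D/4\rfloor$ smallest eigenvalues. We estimate $P_W\theta$ by $P_W\bar X$ and pass $V\cap W^\perp$ to the next step.

Since the split is random, an effect that is large in $B$ is likely to be large in $A$, and so receives little weight. The remaining effects can bias $\bar X$ only along directions in which they inflate the variance, and $W$ avoids those directions.

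\begin{proposition}\label{prop:reduce}
Let $V$ be nonrandom, and let $(\tilde\theta,\tilde\sigma)$ be nonrandom and $K$-accurate. Put $\zeta=\sqrt{(D+e^{70L})/b}$, and suppose that the fraction of outliers in the batch is at most $\eps+\zeta$, where $0\le\eps<1/2$. There are $C,c$ depending only on $K$ such that, if $\zeta\le c$, then with probability at least $1-C/D$,
\[
\|P_W(\bar X-\theta)\|^2\le C\sigma^2\left(\zeta^2+\eps\zeta+\frac{\eps^2}{L}\Big(\frac LD\Big)^{1/4}\right).
\]
\end{proposition}

\subsection{A rate-optimal location estimator}\label{sec:final}

Fix $\delta\in(0,1)$. Let $L_0$ be a large power of two and $C_0$ a large constant, both depending only on $\delta$. Call $k$ \emph{regular} if $n\kappa^2\ge C_0$ and $n\ge C_0d$. If $k$ is not regular, let $\hat\theta_k$ be the pilot of Proposition \ref{prop:pilot} computed from all the data. Otherwise let $L=L(k)$ be the largest power of two not exceeding $L_0\vee\frac1{300}\log(e+n_*)$, and proceed as follows.
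\begin{enumerate}
\item Draw disjoint batches uniformly at random: $S_{\rm pil}$ and $S_{\rm fin}$ of size $\lfloor n/4\rfloor$, and $S_t$ of size $b_t=\lfloor n/(4t^2)\rfloor$ for $t\ge1$. Compute $(\tilde\theta,\tilde\sigma)$ from $S_{\rm pil}$. The same batches and pilots are used for every $k$.
\item Start from $V_1=\R^d$. While $D_t=\dim V_t>L$, apply Section \ref{sec:reduce} to $V_t$ and $S_t$. This gives $W_t$, $\bar X_t$ and $V_{t+1}=V_t\cap W_t^\perp$. Let $T$ be the number of steps.
\item Project $\tilde\theta$ and the batch $S_{\rm fin}$ onto $V_{T+1}$, and compute $\hat\theta_{\rm fin}\in V_{T+1}$ by (\ref{phase}). Output
$\hat\theta_k=\hat\theta_{\rm fin}+\sum_{t\le T}P_{W_t}\bar X_t$.
\end{enumerate}
Since $L=O(\log n)$, the net has polynomial size. The running time is therefore polynomial in $n$ and $d$.

\begin{theorem}\label{thm:upper}
Fix $\delta\in(0,1)$. There are $L_0,C_0,C_1$ depending only on $\delta$ such that, for all $n\ge C_1$, all $d\ge1$ and all $\theta,\gamma,\sigma$,
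\[
P_{\theta,\gamma,\sigma}\Big\{\|\hat\theta_k-\theta\|\le C_1\sigma\,r(k,n,d)\ \text{ for every $k$ with }\|\gamma\|_0\le k<n/2\Big\}\ge1-\delta .
\]
\end{theorem}

\section{Lower bounds}

The matching lower bound holds even when $\sigma$ and $k$ are known.

\begin{theorem}\label{thm:lower}
There is a universal $c>0$ such that, for all $d\ge1$ and $1\le k<n/2$,
\[
\inf_{\hat\theta}\sup_{\theta\in\R^d,\ \|\gamma\|_0\le k}P_{\theta,\gamma,1}\big\{\|\hat\theta-\theta\|\ge c\,r(k,n,d)\big\}\ge c .
\]
\end{theorem}

To see where $\eps\sqrt{d/n}$ comes from, put the inliers at $-\eps v$ and the outliers at $(1-\eps)v$, with $\|v\|\le1$. The mixture has mean zero, and its covariance has a spike of size about $\eps\|v\|^2$. The direction of $v$ cannot be recovered when this spike is well below $\sqrt{d/n}$. That leaves a squared error of $\eps^2\|v\|^2\asymp\eps\sqrt{d/n}$. The same mechanism gives the rate $(d/n)^{1/4}$ for finite Gaussian mixtures \cite{dwyz}.

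The last two terms of (\ref{rate}) are the lower bounds of \cite{kg}. Appendix \ref{app:lower} includes short proofs of them, so that no result of that paper is assumed.

\section{Discussion}

\subsection{The sharp constant in one dimension}

The argument of the last factor in (\ref{popcf}) is at most $\arcsin(\eps/(1-\eps))$ in absolute value. The phase can be followed up to a frequency of about $\sqrt{\log n}/\sigma$. The ratio of these two numbers is the exact minimax error.

\begin{theorem}\label{thm:sharp}
Let $d=1$, and let $k=k_n$ satisfy $k\wedge(n-2k)=n^{1-o(1)}$. Put $a_n=\arcsin(\frac k{n-k})/\sqrt{\log n}$ and fix $\eta\in(0,1)$. There is a polynomial-time estimator, using neither $k$ nor $\sigma$, for which
\[
\lim_{n\to\infty}\ \sup_{\theta,\ \|\gamma\|_0\le k,\ \sigma}P_{\theta,\gamma,\sigma}\big\{|\hat\theta-\theta|>(1+\eta)\sigma a_n\big\}=0 .
\]
Conversely,
\[
\liminf_{n\to\infty}\ \inf_{\hat\theta}\sup_{\theta,\ \|\gamma\|_0\le k}P_{\theta,\gamma,1}\big\{|\hat\theta-\theta|\ge(1-\eta)a_n\big\}\ge\tfrac12 .
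\]
\end{theorem}

In this range, not knowing $k$ and $\sigma$ has no cost even in the constant. The proof is in Appendix \ref{app:sharp}.

\subsection{Null estimation in total variation}

Total variation requires $\sigma^2$ to relative accuracy $r(k,n,d)/\sqrt d$. For large $d$ this cannot be obtained from one coordinate. Appendix \ref{app:tv} obtains it from the average of the Gaussian weights.

\begin{theorem}\label{thm:tv}
Fix $\delta\in(0,1)$. There is $C$ depending only on $\delta$ such that, for $n\ge C$, $d\ge1$ and $1\le k<n/2$, a polynomial-time estimator $\hat\sigma_k^2$ satisfies
\[
\sup_{\theta,\ \|\gamma\|_0\le k,\ \sigma}P_{\theta,\gamma,\sigma}\Big\{\dTV\big(N(\hat\theta_k,\hat\sigma_k^2I_d),N(\theta,\sigma^2I_d)\big)>C\big(1\wedge r(k,n,d)\big)\Big\}\le\delta .
\]
For a universal $c>0$, every estimator of the null distribution has, in the worst case, error at least $c(1\wedge r(k,n,d))$ with probability at least $c$.
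\end{theorem}

\subsection{\texorpdfstring{Adaptation to $k$}{Adaptation to k}}

As in \cite{kg}, we use Lepski's method \cite{lepski}. Let $\tilde\sigma$ be the scale pilot computed from all the data. Let $\hat k$ be the smallest $k\ge0$ such that $\|\hat\theta_k-\hat\theta_l\|\le4C_1\tilde\sigma\,r(l,n,d)$ for all $k\le l<n/2$.

\begin{theorem}\label{thm:adapt}
If $n$ is large enough depending only on $\delta$, and $\|\gamma\|_0\le k<n/2$, then $\|\hat\theta_{\hat k}-\theta\|\le9C_1\sigma\,r(k,n,d)$ with probability at least $1-2\delta$.
\end{theorem}

\begin{proof}
The rate increases with $k$, because $\kappa$ decreases and $x/\log(e+ax)$ increases in $x\ge0$ for every $a\ge0$. Suppose that the event of Theorem \ref{thm:upper} holds and that $\tilde\sigma/\sigma\in[\frac12,2]$. Then $k$ passes the test, so $\hat k\le k$. Hence $\|\hat\theta_{\hat k}-\hat\theta_k\|\le8C_1\sigma r(k,n,d)$, and the triangle inequality finishes the proof.
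\end{proof}

\subsection{Open questions}

We have not determined the sharp constant outside the range of Theorem \ref{thm:sharp}, or the optimal rate for $\sigma^2$ alone when $d$ grows. An unknown covariance matrix of general form is also not covered, since Section \ref{sec:reduce} relies on independence of the noise in orthogonal subspaces.

\section{Proofs}

Throughout the analysis we measure lengths in units of $\sigma$, so that $\sigma=1$.

\subsection{The phase-based estimator}

\begin{proof}[Proof of Proposition \ref{prop:phase}]
Write $\kappa=1-2\eps$, and note that $L/4\le\tau^2\le4L$. For $\|\omega\|\le\tau$, put
\[
\Psi(\omega)=\frac1b\sum_je^{i\langle\omega,X_j-\theta\rangle},\qquad \phi=e^{-\|\omega\|^2/2}\ge e^{-2L},\qquad \xi_j=e^{i\langle\omega,Z_j\rangle}-\phi .
\]
Let $s_j=1$ on $\cI$ and $s_j=-1$ on $\cO$. For $j\in\cO$ let $a_j=1+e^{i\langle\omega,\gamma_j\rangle}$. Then
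\[
\Psi(\omega)=\frac\phi b\sum_js_j+\frac\phi b\sum_{j\in\cO}a_j+U+R,\qquad U=\frac1b\sum_js_j\xi_j,\quad R=\frac1b\sum_{j\in\cO}a_j\xi_j .
\]
Since $|a_j|^2=2\operatorname{Re}a_j$, we have
\[
\beta:=\frac1b\sum_{j\in\cO}\operatorname{Re}a_j=\frac1{2b}\sum_{j\in\cO}|a_j|^2\in[0,2\eps].
\]

The process $U$ does not involve the effects. Symmetrization and contraction, applied to its real and imaginary parts, give $E\sup_{\|\omega\|\le\tau}|U|\le C\tau\sqrt{m/b}$. By the bounded differences inequality, $\sup|U|\le CL/\sqrt b$ with probability at least $1-e^{-L}$. For $R$, use Hoeffding's inequality and a union bound over the at most $be^{CL}$ frequencies in (\ref{phase}). With probability at least $1-Ce^{-L}$, at all of these frequencies,
\[
|R|\le C\sqrt{\frac{\beta(L+\log b)}{b}}\le\phi\beta+\frac{Ce^{2L}(L+\log b)}{b}\le\phi\beta+\frac C{\sqrt b}.
\]
The last step uses $b\ge e^{10L}$.

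Put $\nu=e^{3L}/\sqrt b$. For large $L$ we have $|U|+|R|\le\phi(\beta+\nu)$ and $\nu\le\kappa e^{-2L}\le\kappa/2$. Since $b^{-1}\sum_js_j\ge\kappa$, it follows that on the grid
\[
\operatorname{Re}\Psi\ge\phi\kappa/2\ge b^{-1/2},\qquad |\operatorname{Im}\Psi|\le\phi(3\eps+\nu).
\]
As $|\Psi|\le1$, the first bound gives $|\Arg\Psi|\le\pi/2-b^{-1/2}$. Moreover $|\Arg\Psi|\le C(\eps+\nu)$. This follows by dividing the two bounds when $\eps\le1/4$, and is trivial otherwise.

Now $\hat\psi(\omega)=\Psi(\omega)e^{i\langle\omega,\theta-\tilde\theta\rangle}$. Between consecutive grid points, $\langle\omega,\theta-\tilde\theta\rangle$ changes by at most $K\tau/b<2b^{-1/2}$. The increment of $\Arg\Psi(\omega)+\langle\omega,\theta-\tilde\theta\rangle$ thus lies in $(-\pi,\pi)$, so it equals the principal argument in (\ref{phase}). The sum telescopes to
\begin{equation}\label{telescope}
y_u=\langle u,\theta-\tilde\theta\rangle+\tau^{-1}\Arg\Psi(\tau u).
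\end{equation}
Finally, $\|x\|\le2\max_{u\in\mathcal U}|\langle u,x\rangle|$ for all $x$. Therefore $\|\hat\theta-\theta\|\le4\tau^{-1}\max_u|\Arg\Psi(\tau u)|\le C(\eps+\nu)/\sqrt L$.
\end{proof}

\subsection{Dimension reduction}

\begin{proof}[Proof of Proposition \ref{prop:reduce}]
\textbf{Step 1: moments of the weights.} Put $h=\tilde\sigma^2H\in[H/4,4H]$, $a=\dim A$ and $\eta_j=P_A(\theta+\gamma_j-\tilde\theta)$. Multiply every $w_j$ by $(1+1/h)^{a/2}$, which leaves the $p_j$ unchanged. For $q\ge1$, a Gaussian integral gives
\[
E(w_j^q\mid A)=\frac{(1+1/h)^{qa/2}}{(1+q/h)^{a/2}}\exp\left(-\frac{q\|\eta_j\|^2}{2(h+q)}\right).
\]
Using $x-x^2/2\le\log(1+x)\le x$ for $x\ge0$, and $q/(h+q)\ge1/(h+1)$, we get
\begin{equation}\label{moments}
m_j:=E(w_j\mid A)=e^{-\|\eta_j\|^2/(2h+2)},\qquad E(w_j^q\mid A)\le e^{aq^2/(4h^2)}m_j\le e^{4q^2\lambda}m_j,
\end{equation}
where $\lambda=D/H^2=L^{3/2}D^{-1/2}\le L$. Inliers have $m_j\ge e^{-K^2/2}$. Since $\|P_A\gamma_j\|\le\|\eta_j\|+K$ and $H\ge1$, every $j$ satisfies
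\begin{equation}\label{damp}
m_j\|P_A\gamma_j\|^2\le CH,\qquad m_j\|P_A\gamma_j\|^4\le CH^2 .
\end{equation}
Put $\Lambda=e^{32\lambda}$. If $D\ge L^6$, then $\lambda\le1$. Otherwise $D\Lambda^2\le L^6e^{64L}\le e^{70L}$. In both cases $D\Lambda^2/b\le C\zeta^2$.

\medskip\noindent\textbf{Step 2: sums of the weights.} Given $A$, each of $w_j$, $w_j^2$ and $w_j\|P_A\gamma_j\|^2/H$ has second moment at most $C\Lambda^2$. By Chebyshev's inequality, a sum of such independent terms divided by $b$ is within $\zeta$ of its mean, except with probability $C\Lambda^2/(b\zeta^2)\le C/D$. So for small $\zeta$, except with probability $C/D$,
\[
\frac1b\sum_{\cI}w_j\ge c,\qquad \frac1b\sum_{\cO}w_j\le\eps+2\zeta,\qquad \frac1b\sum_jw_j^2\le2\Lambda,\qquad \frac1b\sum_jw_j\|P_A\gamma_j\|^2\le CH(\eps+\zeta).
\]

We transfer the last bound from $A$ to $B$. Indices with $P_V\gamma_j=0$ contribute nothing. For the others, $F_j=\|P_B\gamma_j\|^2/\|P_A\gamma_j\|^2$ is distributed as a ratio of independent chi-square variables with $\lfloor D/2\rfloor$ and $\lceil D/2\rceil$ degrees of freedom. Hence $E(F_j-1)^2\le C/D$. Conditioning on $A$ and using (\ref{damp}),
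\[
E\,\frac1b\sum_jw_j\|P_A\gamma_j\|^2(F_j-1)^2\le\frac{CH(\eps+\zeta)}{D}.
\]
Since $F_j\le2+(F_j-1)^2$, Markov's inequality gives $b^{-1}\sum_jw_j\|P_B\gamma_j\|^2\le CH(\eps+\zeta)$ except with probability $C/D$.

Next fix $q\ge2$. By (\ref{moments}) and Markov's inequality, $\max_jw_j\le(bD)^{1/q}e^{4q\lambda}$ except with probability $1/D$. As $D\le b$, this gives
\[
\frac Db\max_jw_j\le\sqrt{\frac Db}\;D^{2/q}e^{4q\lambda}.
\]
If $D\ge L^6$, take $q=D^{1/4}$, so that $q\lambda\le1$ and $D^{2/q}\le C$. Otherwise take $q=2$, and the right side is at most $L^9e^{8L}/\sqrt b$. In both cases it is at most $C\zeta$. Writing $p_\cO=\sum_{j\in\cO}p_j$, we have shown that, except with probability $C/D$,
\begin{equation}\label{weights}
D\|p\|^2\le C\zeta^2,\quad D\max_jp_j\le C\zeta,\quad \frac{p_\cO}{1-p_\cO}\le C(\eps+\zeta),\quad \sum_jp_j\|P_B\gamma_j\|^2\le CH(\eps+\zeta).
\end{equation}

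\medskip\noindent\textbf{Step 3: the covariance in $B$.} Condition on $A$ and on all $P_AZ_j$, and assume (\ref{weights}). The weights are now fixed, while the $P_BZ_j$ are still independent standard Gaussian vectors in $B$. Let $\Gamma$ and $Z$ be the matrices with rows $P_B\gamma_j$ and $P_BZ_j$, in an orthonormal basis of $B$. Put $Q=\operatorname{diag}(p)-pp^\top$, so that $0\preceq Q\preceq\operatorname{diag}(p)$ and
\[
\hat\Sigma=(\Gamma+Z)^\top Q(\Gamma+Z).
\]
Let $M=\Gamma^\top Q\Gamma$. Let $\Pi$ be the projection onto the column space of $Q^{1/2}\Gamma$, which has dimension at most $D$. With probability at least $1-Ce^{-D}$,
\begin{gather*}
\|Z^\top QZ-(\tr Q)I\|\le C\big(\sqrt D\,\|p\|+D\max_jp_j\big)\le C\zeta,\\
\|\Pi Q^{1/2}Z\|^2\le CD\max_jp_j\le C\zeta,\qquad \|Z^\top p\|^2\le CD\|p\|^2\le C\zeta^2 .
\end{gather*}
The first line is Bernstein's inequality for weighted chi-square sums, applied on a $\frac14$-net of the unit sphere of $B$. The second consists of the usual norm bounds for a Gaussian matrix with at most $D$ rows and columns, and for a Gaussian vector. The cross term satisfies $2|u^\top\Gamma^\top QZu|\le\frac12u^\top Mu+2\|\Pi Q^{1/2}Zu\|^2$. Therefore
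\[
\tfrac12M-C\zeta I\preceq\hat\Sigma-(\tr Q)I\preceq\tfrac32M+C\zeta I .
\]
The largest eigenvalue of $\hat\Sigma$ on $W$ has index $l=\lfloor D/2\rfloor-\lfloor D/4\rfloor+1\ge D/4$. By monotonicity of eigenvalues and (\ref{weights}), every unit vector $u\in W$ satisfies
\[
u^\top Mu\le3\lambda_l(M)+C\zeta\le\frac{12\tr M}{D}+C\zeta\le C(\eps+\zeta)\frac HD+C\zeta .
\]

\medskip\noindent\textbf{Step 4: the bias.} Let $\bar\gamma=\sum_jp_j\gamma_j$. The effects vanish off $\cO$, so Cauchy--Schwarz gives
\[
\langle u,\bar\gamma\rangle^2\le p_\cO\sum_jp_j\langle u,\gamma_j\rangle^2=p_\cO\big(u^\top Mu+\langle u,\bar\gamma\rangle^2\big).
\]
Rearranging and maximizing over unit $u\in W$, we obtain
\[
\|P_W\bar\gamma\|^2\le C(\eps+\zeta)\Big((\eps+\zeta)\frac HD+\zeta\Big).
\]
The claim follows, since $\|P_W(\bar X-\theta)\|\le\|P_W\bar\gamma\|+\|Z^\top p\|$ and $H/D=L^{-1}(L/D)^{1/4}\le1$.
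\end{proof}

\subsection{The rate-optimal estimator}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Run both pilots with failure probability $\delta/4$. Let $k_0=\|\gamma\|_0$ and $\eps_0=k_0/n$. If $k$ is not regular, then $r(k,n,d)\ge c$. Hence Proposition \ref{prop:pilot}, applied once with $k_0$, proves the bound for all irregular $k\ge k_0$. It remains to treat regular $k\ge k_0$. We choose $K$, then $L_0$, then $C_0$, and finally take $n$ large.

The fraction of outliers in a random batch of size $b$ has mean $\eps_0$ and variance at most $1/(4b)$. So, except with probability $C/C_0$, the fractions in $S_{\rm pil}$ and $S_{\rm fin}$ are at most $\eps_0+\frac14\sqrt{C_0/n}$. For every regular $k\ge k_0$ this is at most $\eps+\kappa/4$. Each of these two batches, with size $b$ and outlier fraction $\eps'$, then has $\eps'<1/2$, $d\le b$ and
\begin{equation}\label{margin}
b(1-2\eps')^2\ge n\kappa^2/20\ge1 .
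\end{equation}
By Proposition \ref{prop:pilot}, the pilots from $S_{\rm pil}$ are $K$-accurate except with probability $\delta/4$. Here $K$ depends on $\delta$ but not on $L_0$ or $C_0$.

The sequence $D_{t+1}=D_t-\lfloor D_t/4\rfloor\le\frac45D_t$ is deterministic, and only its stopping point depends on $k$. Except with probability $\sum_{t:D_t>L_0}D_t^{-1}\le5/L_0$, every $S_t$ that is used has outlier fraction at most $\eps_0+\sqrt{D_t/b_t}$. Condition on batches and pilots with these properties.

Let $L=L(k)$ for a regular $k\ge k_0$. By definition,
\begin{equation}\label{Lbound}
L\asymp\log(e+n_*),\qquad e^{300L}\le e^{300L_0}(e+n_*).
\end{equation}
Since $n_*\le n\kappa^2$, (\ref{margin}) and (\ref{Lbound}) give the hypothesis of Proposition \ref{prop:phase} when $C_0$ is large. Next put $\zeta_t=\sqrt{(D_t+e^{70L})/b_t}$. We have $T\le C\log(ed)$ and $d\le n$, so $b_t\ge n/(8t^2)$ for $t\le T$. With a universal $C$,
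\[
\sum_{t\le T}\zeta_t\le C\,\frac{\sqrt d+e^{35L}\log^2(ed)}{\sqrt n}\le C\zeta,\qquad \zeta:=\frac{\sqrt d+e^{70L}}{\sqrt n}.
\]
The second inequality uses $xy\le x^2+y^2$ and $\log^4(ed)\le C\sqrt d$. By (\ref{Lbound}), $\zeta$ is as small as we wish when $C_0$ and $n$ are large.

Each subspace $V_t$ is independent of the noise in the batch applied to it. We may thus apply Proposition \ref{prop:reduce} with $\eps_0$ at every step, and Proposition \ref{prop:phase} with the actual outlier fraction of $S_{\rm fin}$. The resulting events depend on $k$ only through $L$. Summed over powers of two $L\ge L_0$, their failure probabilities total at most
\[
\sum_L\Big(Ce^{-L}+\sum_{t:D_t>L}\frac C{D_t}\Big)\le\frac C{L_0},
\]
with $C$ depending only on $K$. All the failure probabilities therefore sum to at most $\delta$ for large $L_0$ and $C_0$.

The spaces $W_1,\dots,W_T,V_{T+1}$ are orthogonal and span $\R^d$, and $\sum_{t\le T}(L/D_t)^{1/4}\le C$. On the good event, using $\eps_0\le\eps$,
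\[
\|\hat\theta_k-\theta\|^2\le C\Big(\zeta^2+\eps\zeta+\frac{\eps^2}L\Big)\le C\left(\frac dn+\eps\sqrt{\frac dn}+\frac{\eps^2}L+\frac{Le^{140L}}n\right).
\]
By (\ref{Lbound}) and $n_*\le n\eps^2$,
\begin{equation}\label{absorb}
\frac{Le^{140L}}{n}\le\frac{e^{300L}}{nL}\le C\Big(\frac1n+\frac{\eps^2}L\Big)\le C\,r(k,n,d)^2 .
\end{equation}
This proves the theorem.
\end{proof}

\appendix

\section{Pilot estimators}\label{app:pilot}

\begin{lemma}\label{lem:counts}
Take $b\le n$ independent nondegenerate real Gaussian variables, and let $F(J)$ count those lying in $J$. With probability at least $1-C/x$, every half-line $J$ satisfies $|F(J)-EF(J)|\le x\,(n\,EF(J))^{1/4}$. Here $C$ is universal.
\end{lemma}

\begin{proof}
Consider half-lines of one orientation. Choose $J_i$ with $EF(J_i)=b2^{-i}$, where $J_0=\R$. Symmetrize, order the points, and apply Doob's inequality to the partial sums of the signs. This gives $E\sup_{J\subset J_i}|F(J)-EF(J)|\le4\sqrt{b2^{-i}}$. Hence
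\[
E\sup_J\frac{|F(J)-EF(J)|}{(EF(J))^{1/4}}\le\sum_{i\ge0}\frac{4\sqrt{b2^{-i}}}{(b2^{-i-1})^{1/4}}\le Cn^{1/4},
\]
and Markov's inequality applies.
\end{proof}

\paragraph{The scale pilot.} For a sample of size $b$, let $\tilde\sigma$ be the length of the shortest closed interval containing at least $b/4$ of the first coordinates. Suppose that at least $2b/5$ of the points are inliers. The interval $[\theta_1-\sigma,\theta_1+\sigma]$ has expected count at least $0.27b$. Every interval of length $\sigma/2$ has expected count at most $0.2b$. By Lemma \ref{lem:counts} with $n=b$, we have $\sigma/2\le\tilde\sigma\le2\sigma$ except with probability $C/\sqrt b$.

The next lemma is the subspace filter of \cite{dkklt}, in the form that we need.

\begin{lemma}\label{lem:list}
Let $x_1,\dots,x_b\in\R^d$. Suppose that a set $G$ of at least $2b/5$ indices satisfies $\sum_{j\in G}(x_j-\theta)(x_j-\theta)^\top\preceq bs^2I$. Given $s$, one can compute in polynomial time an affine subspace such that at least $b/5$ of the points have their projection onto it within $12s$ of $\theta$.
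\end{lemma}

\begin{proof}
Start with weights $w_j=1$. Let $\mu$ be the weighted mean, and let $(\lambda_i,v_i)$ be the eigenpairs of $M=\sum_jw_j(x_j-\mu)(x_j-\mu)^\top$. While $d\ge10$ and $\lambda_{10}>10bs^2$, put
\[
t_j=\sum_{i\le10}\frac{\langle v_i,x_j-\mu\rangle^2}{\lambda_i},\qquad w_j\leftarrow w_j\Big(1-\frac{t_j}{\max_{l:w_l>0}t_l}\Big).
\]
Each round sets a weight to zero, so there are at most $b$ rounds. Before an update, $\sum_jw_jt_j=10$. Let $w_G$ and $\mu_G$ be the total weight and weighted mean of $G$. The contribution of $G$ to $M$ is
\[
\sum_{j\in G}w_j(x_j-\mu_G)(x_j-\mu_G)^\top+w_G(\mu_G-\mu)(\mu_G-\mu)^\top .
\]
The first matrix is at most $bs^2I$. The second has rank at most one and is at most $M$. Hence $\sum_Gw_jt_j\le1+1$. So $G$ bears at most a fifth of the weight removed, and $w_G\ge b/5$ throughout.

At termination let $U$ be spanned by the first $9\wedge d$ eigenvectors, and output $\mu+U$. We have $\|\mu_G-\theta\|^2\le bs^2/w_G\le5s^2$ and $\|P_{U^\perp}(\mu_G-\mu)\|^2\le10bs^2/w_G\le50s^2$. Thus $\|P_{U^\perp}(\mu-\theta)\|^2\le87s^2$. Also $\sum_G\|P_U(x_j-\theta)\|^2\le9bs^2$, so at least $b/5$ terms of this sum are at most $45s^2$. Since $87+45<144$, the claim follows.
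\end{proof}

\paragraph{The location pilot.} Split the sample at random into halves $S^1,S^2$. On $S^i$, compute the scale pilot $\tilde\sigma_i$ and apply Lemma \ref{lem:list} with $s=8\tilde\sigma_i\sqrt{1+d/n}$. Let $\mathcal L_i$ consist of the projections of $\lceil5\log(8/\delta)\rceil$ independently chosen random points of $S^i$. Put $\rho=400\tilde\sigma_1\sqrt{1+d/n}$. A \emph{candidate} is a pair $a=(a_1,a_2)\in\mathcal L_1\times\mathcal L_2$ with $\|a_1-a_2\|\le2\rho$.

For candidates $a,a'$, let $h=\|a_1-a_1'\|/10$. For $i=1,2$ and $j\in S^{3-i}$, define
\[
Y_j=\Big\langle X_j-\frac{a_i+a_i'}2,\ \frac{a_i'-a_i}{\|a_i'-a_i\|}\Big\rangle,\qquad F_i(t)=\#\{j\in S^{3-i}:|Y_j-t|\le h\},
\]
and set
\[
T(a,a')=\sum_{i=1}^2\Big(\max_{t\le0}F_i(t)-\max_{t\ge0}F_i(t)\Big).
\]
If $a_i=a_i'$ for some $i$, set $T(a,a')=0$. Then $T(a',a)=-T(a,a')$. Following Birg\'e \cite{birge}, let $\hat a$ minimize
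\[
R(a)=\max\{\|a_1-a_1'\|:T(a,a')\le0\}
\]
over candidates, and output $\tilde\theta=\hat a_1$. If there is no candidate, output $0$.

\begin{proof}[Proof of Proposition \ref{prop:pilot}]
The claim about $\tilde\sigma$ was proved above. Take $\sigma=1$. With probability tending to one, uniformly in the parameters, each half has inlier fraction at least $2/5$, both $\tilde\sigma_i$ lie in $[\frac12,2]$, and $\|\sum_jZ_jZ_j^\top\|\le5(n+d)$. Lemma \ref{lem:list} then applies to both halves. So, except with probability $\delta/2$, some candidate $a$ has $\|a_i-\theta\|\le192\sqrt{1+d/n}\le\rho$ for $i=1,2$.

We use two further events, which together fail with probability at most $\delta/4$. First, the number of inliers minus the number of outliers in each half is at least $-C\sqrt n$, by Chebyshev's inequality. Second, Lemma \ref{lem:counts} holds with $x=C$ for the $Y_j$ associated with every pair of distinct points in each $\mathcal L_i$, separately for inliers and for outliers. For this we condition on the split and on $\mathcal L_i$, which is independent of the noise in $S^{3-i}$. The number of pairs is bounded.

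We claim that $T(a,a')>0$ whenever $h\ge4\rho$ and $h^2\ge C\log(e+1/(n\kappa^2))$. This suffices, because antisymmetry gives $\|\hat a_1-a_1\|\le R(a)\vee R(\hat a)=R(a)$, and the claim bounds $R(a)$.

Fix $i$. We have $h\ge1$ and $\|a_i-a_i'\|\ge10h-4\rho\ge9h$. The common mean $y$ of the inlier $Y_j$ therefore satisfies $y\le-4h$. Let $t\ge0$ maximize $F_i$ on $[0,\infty)$. We choose a competing window for which the inliers are in the best possible position. Put
\[
p(x)=P\{|x+Z|\le h\},\quad Z\sim N(0,1),\qquad f(x)=p(x-t')-p(x-t).
\]
For $t'=y$ we have $f'(y)<0$. For $t'=y+h/2$ we have $f'(y)\ge\varphi(h/2)-\varphi(3h/2)-\varphi(3h)>0$. Choose $t'\in(y,y+h/2)$ with $f'(y)=0$.

The function $f'/\varphi$ is an exponential sum with exponents $t'-h<t'+h<t-h<t+h$ and signs $+,-,-,+$. By Descartes' rule of signs it has at most two real zeros. Since $f$ is odd about $(t+t')/2$, these are $y$ and its mirror image. Also $f(y)>0$, and $f$ vanishes at infinity. Consequently
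\[
\sup_x|f(x)|=f(y)=:1-q,\qquad 0\le q\le\bar q:=3e^{-h^2/8}.
\]

Let $g=\mathbf 1_{[t'-h,t'+h]}-\mathbf 1_{[t-h,t+h]}$, so that $f=g*\varphi$. We can write
\[
1-g=\mathbf 1_{(-\infty,t'-h)}+\mathbf 1_{(t'+h,\infty)}+\mathbf 1_{[t-h,\infty)}-\mathbf 1_{(t+h,\infty)},
\]
and each of the four indicators is at most $1-g$. The function $1+g$ has a decomposition of the same kind. Lemma \ref{lem:counts} is uniform over half-lines, so it applies although $t,t',h$ depend on the data. If the half has $n_I$ inliers and $n_O$ outliers, it gives
\[
\sum_{\cI}(1-g(Y_j))\le n_Iq+C\sqrt n\,q^{1/4},\qquad \sum_{\cO}(1+g(Y_j))\ge\big(v-C(nv)^{1/4}\big)_+,
\]
where $v=\sum_\cO(1+f(EY_j))\ge n_Oq$. The last lower bound is nondecreasing in $v$, so it is at least $n_Oq-C\sqrt n\,q^{1/4}$. Using $n_I-n_O\ge-C\sqrt n$, we find
\[
F_i(t')-F_i(t)\ge(n_I-n_O)(1-q)-C\sqrt n\,q^{1/4}\ge(n_I-n_O)(1-\bar q)-C\sqrt n\,\bar q^{1/4}.
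\]
Since $t'<0$, adding the two halves gives $T(a,a')\ge n\kappa(1-\bar q)-C\sqrt n\,\bar q^{1/4}$. This is positive under the assumed lower bound on $h$.
\end{proof}

\section{Lower bounds}\label{app:lower}

Suppose that the $n$ means are drawn independently from $(1-p)\delta_\theta+pQ$. Conditioning on at most $k$ draws from $Q$ gives a prior on our parameter space. It changes the law of the data by at most $P\{\mathrm{Bin}(n,p)>k\}$ in total variation. We call this the conditioning cost.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
It suffices to treat the four terms of (\ref{rate}) separately. The first is the classical bound with $\gamma=0$. For the third and fourth we put all means on the first axis, which reduces the problem to $d=1$.

\medskip\noindent\textbf{The fourth term.} We adapt the construction of \cite{kg}. Split the indices into groups of sizes $n_0=\lfloor n/2\rfloor$ and $n_1=\lceil n/2\rceil$. Under $P_*$, the groups have means $0$ and $\mu$. Obtain $P_0$ by moving a uniformly random set of $n_1-k$ means from $\mu$ to $0$. Obtain $P_1$ by moving a uniformly random set of $n_0-k$ means from $0$ to $\mu$. These are mixtures over our parameter space with $\theta=0$ and $\theta=\mu$. At most $n\kappa$ means are moved, within a group of size at least $n/3$. For two independent copies $S,S'$ of the moved set, Hoeffding's comparison of hypergeometric and binomial laws gives
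\[
1+\chi^2(P_i\,\|\,P_*)=Ee^{\mu^2|S\cap S'|}\le\exp\big(3n\kappa^2(e^{\mu^2}-1)\big).
\]
Take $\mu^2=\log(1+\frac1{30n\kappa^2})\ge\frac1{30}\log(1+\frac1{n\kappa^2})$. Then $\dTV(P_0,P_1)\le\sqrt{e^{0.1}-1}<1/3$, and the two-point bound applies.

\medskip\noindent\textbf{The third term.} If $n_*\le16$, then $\eps^2\le64/n$ or $n\kappa^2\le256$. The term is then dominated, up to a constant, by the first or the fourth. So assume $n_*>16$, and put $p=\eps-2/\sqrt n$. Then $p\ge\eps/2$, $1-2p\le2\kappa$, and the conditioning cost is at most $1/16$.

We match moments by duality, as in \cite{lns}. For an integer $\ell\ge1$, put $M=\sqrt{\ell/(2e)}$ and $\mu=p/(3\sqrt\ell)\le M/2$. For a polynomial $q$ of degree at most $\ell$, Bernstein's inequality states that $|q'(x)|\le\ell(M^2-x^2)^{-1/2}\sup_{[-M,M]}|q|$ for $|x|<M$. Hence $|q(\mu)-q(0)|\le p\sup_{[-M,M]}|q|$. By the Hahn--Banach and Riesz theorems, there is a signed measure $\nu$ on $[-M,M]$, of norm at most $p$, whose moments up to order $\ell$ equal those of $\delta_\mu-\delta_0$. Its positive and negative parts $\nu_\pm$ have equal mass, at most $p/2$. With $a=(1-2p)(1+p)$ and $a'=p(1-2p)-a\nu_+(\R)\ge0$, define the probability measures
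\[
G_0=(1-p)\delta_0+2p^2\delta_\mu+a\nu_++a'\delta_0,\qquad G_1=(1-p)\delta_\mu+2p^2\delta_0+a\nu_-+a'\delta_0 .
\]
The atoms of mass $2p^2$ are the device of \cite{kg} for producing the factor $1-2p$. Indeed $G_1-G_0=a(\delta_\mu-\delta_0-\nu)$. The moments $m_j$ of this difference vanish for $j\le\ell$. They satisfy $|m_j|\le2apM^j$ for $j>\ell$, since $\mu\le pM$. By $G_0*\varphi\ge\varphi/2$ and the Hermite expansion,
\[
\chi^2(G_1*\varphi\,\|\,G_0*\varphi)\le2\sum_{j>\ell}\frac{m_j^2}{j!}\le8a^2p^2\sum_{j>\ell}\Big(\frac{eM^2}j\Big)^j\le72\,\kappa^2\eps^2\,2^{-\ell}.
\]
With $\ell=\lceil\log_2(720n_*)\rceil$ this is at most $1/(10n)$, so the $n$-fold products are within $1/6$ in total variation. The null locations differ by $\mu\asymp\eps/\sqrt{\log(e+n_*)}$, and the two-point bound applies after conditioning.

\medskip\noindent\textbf{The second term.} If $d>n\eps^2$, it is at most $d/n$. If $d<20$, it is at most a constant times the sum of the first and third terms, because $\sqrt x\le C(1+x/\log(e+x))$ for $x=n\eps^2$. So assume $20\le d\le n\eps^2$, and put
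\[
p=\frac\eps{10},\qquad t^2=\frac1{10p}\sqrt{\frac dn}\le1 .
\]
Let $U+p$ be Bernoulli$(p)$. For a unit vector $v$, let $P_v$ be the law of $tUv+Z$, where $Z\sim N(0,I_d)$ is independent of $U$. Its null location is $-ptv$, and the conditioning cost is at most $1/10$. Let $U'$ be an independent copy of $U$. Since $EU=0$ and $e^x\le1+x+x^2$ on $[-1,1]$,
\[
\chi^2\big(P_v\,\|\,N(0,I_d)\big)=Ee^{t^2UU'}-1\le t^4p^2=\frac{d}{100n}.
\]
Thus every $P_v^{\otimes n}$ has Kullback--Leibler divergence at most $d/100$ from one fixed law. By the Gilbert--Varshamov bound, the unit sphere contains a $\frac12$-separated set of at least $e^{d/8}$ points. By Fano's inequality, any estimator has error at least $pt/4$ with probability at least $1/2$ for one of them. After conditioning, this probability is still at least $2/5$. Finally, $(pt)^2=\frac{\eps}{100}\sqrt{d/n}$.
\end{proof}

\section{The sharp constant}\label{app:sharp}

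\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix a small $\alpha>0$ and put $\vartheta=\arcsin(\eps/(1-\eps))$. Then $\vartheta\ge\eps$ and $\pi/2-\vartheta\ge1-\sin\vartheta\ge\kappa$. Both $\eps$ and $\kappa$ are $n^{-o(1)}$.

\medskip\noindent\textbf{Upper bound.} Let $\tilde\theta$ be the sample median. It lies in the range of the inliers, so $|\tilde\theta-\theta|\le2\sigma\sqrt{\log n}$ with probability tending to one. Let $s$ be the scale pilot rounded down to an integer power of two. With probability tending to one, $s$ is one of at most four nonrandom numbers in $[\sigma/4,2\sigma]$. Put $\omega_l=l/(ns)$, and define $\hat\psi$ and $\Psi$ as before, from all $n$ points. Let $\hat l$ be the largest $l\le n^2$ such that $|\hat\psi(\omega_i)|\ge n^{\alpha-1/2}$ for all $0\le i\le l$. Set
\[
\hat\theta=\tilde\theta+\frac1{\omega_{\hat l}}\sum_{l=1}^{\hat l}\Arg\frac{\hat\psi(\omega_l)}{\hat\psi(\omega_{l-1})},
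\]
with $\hat\theta=\tilde\theta$ if $\hat l=0$.

Let $\bar\Psi(\omega)=E\Psi(\omega)$ for nonrandom $\omega$. By Hoeffding's inequality and a union bound over the possible grids, $|\Psi-\bar\Psi|\le C\sqrt{\log n/n}$ at all $\omega_l$, $l\le n^2$, with probability tending to one. By (\ref{popcf}), $|\bar\Psi(\omega)|\ge\kappa e^{-\sigma^2\omega^2/2}$ and $|\Arg\bar\Psi(\omega)|\le\vartheta$. Since $|\hat\psi|=|\Psi|$, for large $n$ we obtain
\[
\sigma^2\omega_{\hat l}^2\ge(1-3\alpha)\log n,\qquad \max_{l\le\hat l}|\Arg\Psi(\omega_l)|\le\vartheta+Cn^{-\alpha}\sqrt{\log n}\le\frac\pi2-\frac\kappa2 .
\]
The increments of $\omega_l(\theta-\tilde\theta)$ are $O(\sqrt{\log n}/n)=o(\kappa)$. The sum therefore telescopes as in (\ref{telescope}), and
\[
|\hat\theta-\theta|\le\frac{(1+o(1))\,\sigma\vartheta}{\sqrt{(1-3\alpha)\log n}} .
\]
Choose $\alpha$ small in terms of $\eta$.

\medskip\noindent\textbf{Lower bound.} As in \cite{caijin,kg}, we make two characteristic functions agree on an interval. To do so with the least contamination, we use the expansion behind the sharp Bernstein inequality for differences of band-limited functions \cite[Chapter 11]{boas}. Put
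\[
\tau^2=(1+\alpha)\log n,\qquad p=(1-2\alpha)\eps,\qquad \mu=\frac1\tau\arcsin\frac p{1-p},\qquad x_j=\frac{(2j+1)\pi}{2\tau}>\mu .
\]
The functions $\sin(x_jt)$, $j\ge0$, form an orthogonal basis of $L^2[0,\tau]$. The coefficients of $\sin(\mu t)$ in this basis are
\[
c_j=\frac2\tau\int_0^\tau\sin(\mu t)\sin(x_jt)\,dt=\frac{2(-1)^j\mu\cos(\mu\tau)}{\tau(x_j^2-\mu^2)} .
\]
The series $g(t)=\sum_jc_j\sin(x_jt)$ converges uniformly, equals $\sin(\mu t)$ on $[-\tau,\tau]$, and satisfies $g(t+2\tau)=-g(t)$. So $|g|\le1$ and $g$ is $\mu$-Lipschitz. Since $\sin(x_j\tau)=(-1)^j$, we have $\sum_j|c_j|=g(\tau)=p/(1-p)$.

Let $\nu=\sum_jc_j(\delta_{x_j}-\delta_{-x_j})$. Each of $\nu_\pm$ has mass $p/(1-p)$, so $G_\pm=(1-p)(\delta_{\pm\mu}+\nu_\mp)$ are probability measures. With $G_*$ the standard Cauchy law, define
\[
f_\pm=\big((1-\alpha\eps)G_\pm+\alpha\eps\,G_*\big)*\varphi .
\]
The atom at $\pm\mu$ has mass at least $1-(1-\alpha)\eps$. As $k\to\infty$, the conditioning cost tends to zero. We have $f_-(x)\ge c\alpha\eps/(1+x^2)$. The Fourier transform of $f_+-f_-$ is $(\sin(\mu t)-g(t))e^{-t^2/2}$ times a constant of modulus at most $2$. It is Lipschitz and vanishes on $[-\tau,\tau]$. Plancherel's theorem, applied to it and to its first derivative, gives
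\[
\chi^2(f_+\,\|\,f_-)\le\frac C{\alpha\eps}\int(1+x^2)(f_+-f_-)^2\,dx\le\frac C{\alpha\eps}\int_{|t|\ge\tau}(1+t^2)e^{-t^2}\,dt=n^{-1-\alpha+o(1)} .
\]
The total variation distance between the $n$-fold products thus tends to zero. So any estimator has error at least $\mu$ with worst-case probability at least $1/2-o(1)$.

Finally, $p/(1-p)\ge(1-4\alpha)\eps/(1-\eps)$, and $\arcsin(x)/x$ extends to a positive continuous function on $[0,1]$. Hence $\mu/a_n\to1$ as $\alpha\to0$, uniformly in $\eps$. For small $\alpha$ we get $\mu\ge(1-\eta)a_n$.
\end{proof}

\section{Null estimation in total variation}\label{app:tv}

\begin{proof}[Proof of Theorem \ref{thm:tv}]
For the lower bound, replace an estimator by a member of $\{N(\mu,I_d):\mu\in\R^d\}$ that is nearly closest to it. Then apply Theorem \ref{thm:lower}, using $\dTV(N(\mu,I_d),N(\theta,I_d))\asymp1\wedge\|\mu-\theta\|$.

For the upper bound, take $\sigma=1$. We may assume that $r=r(k,n,d)$ is below a small constant, since otherwise the claim is trivial. Then $k$ is regular. Let $L=L(k)$. By (\ref{absorb}), $\eps/\sqrt L+e^{8L}/\sqrt n\le Cr$. The batches of Section \ref{sec:final} leave $b\ge n/12$ observations unused, and we compute $\hat\sigma_k^2$ from these. With the desired probability, $\|\hat\theta_k-\theta\|\le Cr$, $\tilde\sigma\in[\frac12,2]$, and the unused observations have outlier fraction $\eps'\le\eps+C/\sqrt n\le1/2$. Condition on the batches and on these two estimates. By Pinsker's inequality, it suffices to prove $\sqrt d\,|\hat\sigma_k^2-1|\le Cr$.

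\medskip\noindent\textbf{Case 1: $d\le L$.} We use a two-frequency version of the variance estimator of \cite{kg}. Let $\hat\psi$ be the empirical characteristic function of the first coordinates, put $\tau=\sqrt L/\tilde\sigma$, and set
\[
\hat\sigma_k^2=\min_{\omega\in\{\tau,2\tau\}}\frac{-2\log|\hat\psi(\omega)|}{\omega^2}.
\]
At both frequencies $e^{\omega^2/2}|E\hat\psi(\omega)|\le1$. Since $\cos x+\cos2x\ge-9/8$, at one of them this quantity is at least $1-\frac{25}{16}\eps'\ge\frac7{32}$. By Chebyshev's inequality, $e^{\omega^2/2}|\hat\psi-E\hat\psi|\le Ce^{8L}/\sqrt n$ at both, with the desired probability. Thus $|\hat\sigma_k^2-1|\le C(\eps+e^{8L}/\sqrt n)/L$, which suffices because $d\le L$.

\medskip\noindent\textbf{Case 2: $d>L$.} Set
\[
h=\tilde\sigma^2\sqrt{d/L},\qquad \bar w=\frac1b\sum_je^{-\|X_j-\hat\theta_k\|^2/(2h)},\qquad \hat\sigma_k^2=h(\bar w^{-2/d}-1).
\]
Let $F=(1+1/h)^{d/2}\bar w$, so that $\hat\sigma_k^2-1=(h+1)(F^{-2/d}-1)$. Apply the computation (\ref{moments}) with $A=\R^d$. The mean of $F$ lies between $(1-\eps')e^{-Cr^2/h}$ and $1$, and its variance is at most $e^{16L}/b$. With the desired probability, $|\log F|\le C(\eps+r^2/h+e^{8L}/\sqrt n)\le C$. Since $h\asymp\sqrt{d/L}\ge1$,
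\[
\sqrt d\,|\hat\sigma_k^2-1|\le\frac{Ch}{\sqrt d}|\log F|\le C\Big(\frac\eps{\sqrt L}+r^2+\frac{e^{8L}}{\sqrt n}\Big)\le Cr .\qedhere
\]
\end{proof}

\end{document}
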